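\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.05in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sa}{\mathsf a}
\DeclareMathOperator{\sech}{sech}
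\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Failure of asymptotic stability of the $\phi^4$ kink]{Failure of Asymptotic Stability of the $\phi^4$ Kink under Flat Perturbations of the Potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth even double-well potential that equals the $\phi^4$ potential on the whole interval between the vacua, is arbitrarily close to it in $C^\infty$, and has a kink that is not asymptotically stable. The kink is a limit, in the energy norm, of nonstationary time-periodic solutions. Its profile, its linearized operator and all of its Fermi golden rule coefficients are exactly those of the $\phi^4$ model. Hence no criterion based on these data can give asymptotic stability of the $\phi^4$ kink without symmetry, and the known criteria do not extend to kinks with a threshold resonance.

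The periodic solutions consist of the kink and two distant small breathers. The tails of the breathers pass through the kink by means of the resonance, and their attraction is balanced by the pressure of a trapped standing wave. We cancel the radiation in finitely many harmonics by interference, and in all remaining harmonics by inverting a Fourier integral operator in the tail of the kink.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Scalar field equation}
We study the equation
\begin{equation}\label{eq:field}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad (t,x)\in\R\times\R,
\end{equation}
for a smooth double-well potential $W$. The basic example is the $\phi^4$ model, whose potential and kink are
\[
W_0(\phi)=\tfrac18(1-\phi^2)^2,\qquad H(x)=\tanh(x/2).
\]
We write $\boldsymbol\phi=(\phi,\partial_t\phi)$ and $\mathbf H=(H,0)$, and we denote by $\mathbf H_c$ the kink boosted to velocity $c\in(-1,1)$. The kink is \emph{asymptotically stable} if every solution that starts close enough to $\mathbf H$ in $H^1\times L^2$ satisfies
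\begin{equation}\label{eq:AS}
\lim_{t\to\infty}\|\boldsymbol\phi(t,\cdot+y(t))-\mathbf H_c\|_{(H^1\times L^2)(-R,R)}=0\qquad\text{for all }R>0,
\end{equation}
for some $c$ and some function $y$. The linearized operator
\[
L_0=-\partial_x^2+1-\tfrac32\sech^2(x/2)
\]
has the translation mode $H'$, an odd internal mode with eigenvalue $\frac34$, and the even threshold resonance $3H^2-1$.

For odd perturbations, which do not see the resonance, asymptotic stability was proved by Kowalczyk, Martel and Mu\~noz \cite{KMM}. Chen, Li and Yang \cite{CLY} recently removed the symmetry assumption for kinks with one internal mode and no threshold resonance, under a repulsivity condition and a Fermi golden rule. Their theorem applies to perturbations of $W_0$ that destroy the resonance. The resonant case is the main open problem of the subject. A natural guess is that the resonance behaves like one more internal mode: its second harmonic lies in the continuous spectrum, so that a further Fermi golden rule should damp it. We show that no principle of this kind gives asymptotic stability.

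\subsection{Main result}
\begin{theorem}\label{thm:main}
Let $N\in\N$ and $\delta>0$. There is an even potential $W\in C^\infty(\R)$, positive outside $\{\pm1\}$, with the following properties.
\begin{enumerate}
\item $W=W_0$ on $[-1,1]$, $W'=W_0'$ outside $[-1-\delta,1+\delta]$, and $\|W-W_0\|_{C^N(\R)}\le\delta$.
\item Equation \eqref{eq:field} has smooth, nonstationary, time-periodic solutions $\phi_j$, $j\ge1$, such that $\phi_j-H$ decays exponentially in $x$, the periods tend to $2\pi$, and
\[
\lim_{j\to\infty}\ \sup_{t\in\R}\|\boldsymbol\phi_j(t)-\mathbf H\|_{H^1\times L^2}=0 .
\]
\end{enumerate}
None of the $\phi_j$ satisfies \eqref{eq:AS}. In particular, the kink $H$ is not asymptotically stable for $W$.
\end{theorem}

\begin{remark}
The kink takes its values in $(-1,1)$, and $W-W_0$ vanishes to infinite order at $\pm1$. Thus $W$ and $W_0$ have the same kink, the same functions $W^{(j)}(H)$ for all $j$, and the same Taylor series at the vacua. Spectral hypotheses, repulsivity conditions, normal forms and Fermi golden rules of any order cannot distinguish them. For instance, the criterion of \cite{KM1} shows that $H$ is asymptotically stable for $W$ under odd perturbations. A proof of asymptotic stability for $W_0$ without symmetry would have to use the exact values of $W_0$ outside $[-1,1]$.
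\end{remark}

\begin{remark}
The potential $W$ is not analytic at $\pm1$. Theorem~\ref{thm:main} does not decide whether the kink is asymptotically stable for the quartic polynomial $W_0$ itself, and that question remains open.
\end{remark}

\begin{remark}\label{rem:idea}
Each $\phi_j$ has frequency $\omega=\sqrt{1-\eps^2}$ for some small $\eps$. It consists of the kink and two breathers of amplitude about $\eps$, placed at $x=\pm L$. At the kink their tails have amplitude $\alpha\simeq\eps^{M+1}$, where $M\to\infty$ along the sequence. The resonance lets the tails join across the kink, which gives an attraction of size $\eps^2\alpha^2$. It is balanced by a standing wave of frequency $2\omega$ and amplitude $\eps\alpha$ between the breathers.

The kink radiates in every harmonic, and all of this radiation has to be cancelled. Since $\alpha$ is a high power of $\eps$, a $C^N$-small change of $W$ at the peak value of the breathers can cancel any fixed number of harmonics. What is left is smaller than a high power of $\alpha$. We cancel it by changing $W$ at distance about $\alpha$ from the vacua. The corresponding level curves of $\phi$ become tangent to light rays in the tail of the kink, and the radiation emitted at these points can be prescribed.
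\end{remark}

\subsection{Literature}
Orbital stability of kinks goes back to Henry, Perez and Wreszinski \cite{HPW}. For asymptotic stability in weighted spaces, under flatness assumptions on the nonlinearity, see Kopylova and Komech \cite{KK}. The energy space theory began with \cite{KMM}. It was extended to moving kinks without internal modes in \cite{KMMV}, to odd perturbations with internal modes in \cite{KM1,CM}, and to moving kinks with an internal mode in \cite{CLY}. The hypotheses of these virial results concern only the restriction of $W$ to the range of the kink, and each of them keeps a threshold resonance away from the perturbation. Dispersive information in the presence of an internal mode is obtained in \cite{DM,CDKP}. For a resonant soliton of the cubic Klein--Gordon equation, Palacios and Pusateri \cite{PP} control the local energy up to exponentially long times.

The sine-Gordon kink has a resonance and is not asymptotically stable in the energy space, because of Segur's wobbling kinks \cite{Seg}; see \cite{AMP,CLL,LS,CL} for the stability that survives. That example relies on integrability, and the coupling of its resonance to the second harmonic vanishes. Sine-Gordon breathers do not persist under broad classes of analytic perturbations \cite{BMW,Den}. Kowalczyk and Martel \cite{KM2} single out the existence of wobbling kinks near the $\phi^4$ kink as an open question. In a model problem they prove that a Fermi golden rule at the threshold forces small breathers to stay many widths away from the origin. Our breathers sit at distance $M\eps^{-1}\log(1/\eps)$ from the kink, in agreement with this.

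Several ingredients of the proof come from earlier work. The formal breather is the one of Dashen, Hasslacher and Neveu \cite{DHN}. Segur and Kruskal \cite{SK} found that it radiates beyond all orders. Rigorous results in this direction, which treat $x$ as the evolution variable as we do, are in \cite{GS,Lu,GGSZ}. The idea that two radiating pulses can bind when their outer tails cancel is known for ordinary differential equations with a saddle-center \cite{MHO,CMYK}. We also use a linear version of Shatah's normal form \cite{Sha} and Moser's iteration \cite{Mos,SR}.

\subsection{Notation}
Throughout, $\omega=\sqrt{1-\eps^2}$, $\tau=\omega t\in\T=\R/2\pi\Z$, and $k_n=\sqrt{n^2\omega^2-1}$ for $n\ge2$. Functions of $(\tau,x)$ are even in $\tau$ and are written $f=\sum_{n\ge0}f_n(x)\cos n\tau$. We let $\Pi^\perp f=f-f_1\cos\tau$. For sequences, $|r|_s^2=\sum_n n^{2s}|r_n|^2$.

The parameters are chosen in the following order: an absolute constant $\sigma_0$, a large integer $M$ depending on $N$, a large integer $K$, and finally a small $\eps$. In an expression $\eps^{-C}$, the exponent never depends on $M$ or $K$. Implicit constants may depend on $M$ and, unless stated otherwise, on $K$. The symbols $o(1)$ and $O(\eps^\infty)$ refer to $\eps\to0$ with the other parameters fixed.

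\subsection{Organization of the paper}
Section~\ref{sec:setup} states the result at one scale and introduces the ansatz. Section~\ref{sec:linear} contains the linear theory. The harmonics $n\le K$ are controlled in Section~\ref{sec:low} and the harmonics $n>K$ in Section~\ref{sec:high}. Section~\ref{sec:closing} solves the nonlinear problem and combines infinitely many scales. Two technical lemmas are proved in Appendix~\ref{app}.

\section{Setting up the analysis on the half-line}\label{sec:setup}
For $g\in C_c^\infty(\R)$ supported in $[0,\infty)$, set
\[
W_g(\phi)=W_0(\phi)+\int_0^{|\phi|-1}g(z)\ud z .
\]
Theorem~\ref{thm:main} will follow from repeated use of the next proposition, in which $g_*$ stands for the changes made at smaller scales.

\begin{proposition}\label{prop:one}
Let $N\in\N$ and $\delta\in(0,1)$. There exist $0<z_0<z_1<\delta$, $N_*\in\N$, $\delta_*,\kappa>0$ and $\omega\in(1-\delta,1)$ such that the following holds. For every smooth $g_*$ supported in $[0,z_0]$ with $\|g_*\|_{C^{N_*}}\le\delta_*$, there are a smooth $g$ supported in $[z_0,z_1]$ and a smooth $2\pi/\omega$-periodic solution $\phi$ of \eqref{eq:field} for $W=W_{g_*+g}$, with
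\[
\|g\|_{C^N}\le\delta,\quad |\phi|\le1+z_1,\quad \sup_t\|\boldsymbol\phi(t)-\mathbf H\|_{H^1\times L^2}\le\delta,\quad \phi(\pi/\omega,0)=-\phi(0,0)\ge z_0 .
\]
Moreover, for each $s$ there is $s'$ such that $\|g\|_{C^s}+\|e^{\kappa\langle x\rangle}(\phi-H)\|_{C^s}$ is bounded in terms of $\|g_*\|_{C^{s'}}$.
\end{proposition}

We look for a solution with the symmetry $\phi(\tau+\pi,-x)=-\phi(\tau,x)$. It is enough to find $\phi>-1$ on $\T\times[0,\infty)$ such that
\begin{gather}
\omega^2\partial_\tau^2\phi-\partial_x^2\phi+W_0'(\phi)+(g_*+g)(\phi-1)=0,\label{eq:half}\\
\phi_n(0)=0\quad(n\text{ even}),\qquad \phi_n'(0)=0\quad(n\text{ odd}).\label{eq:bc}
\end{gather}
Indeed, the symmetric extension is then $C^1$ across $x=0$, and it is smooth by the equation.

\subsection{Jost functions}
The equation $L_0e=(1+k^2)e$ has the solution
\[
e(x,k)=e^{ikx}\,\frac{3H^2-1-4k^2-6ikH}{2-4k^2-6ik}=e^{ikx}\big(1+O(e^{-x}\langle k\rangle^{-1})\big).
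\]
The bound holds for $x\ge0$, for real $k$ and for $k=\pm i\eps$. The denominator equals $-4(k+i)(k+\frac i2)$. For $k>0$ let $\vartheta(k)=\arg[(k+i)(k+\frac i2)]$. For $n\ge2$ define
\[
\theta_n=\begin{cases}\vartheta(k_n),&n\text{ odd},\\ \vartheta(k_n)-\frac\pi2,&n\text{ even},\end{cases}
\qquad \psi_n=\Re\big(e^{i\theta_n}e(\cdot,k_n)\big)=\cos(k_nx+\theta_n)+O(e^{-x}/n).
\]
The function $\psi_n$ is even for odd $n$ and odd for even $n$. Hence, for $n\ge2$, condition \eqref{eq:bc} for $\phi=H+u$ is the vanishing of
\[
m_n(u)=u_n'(0)\psi_n(0)-u_n(0)\psi_n'(0).
\]
We write $m(u)=(m_n(u))_{n\ge2}$. The even solution of $L_0\psi=\omega^2\psi$ is
\[
\psi_1=\tfrac12\big(e(\cdot,-i\eps)+\varkappa\,e(\cdot,i\eps)\big),\qquad \varkappa=\frac{2+6\eps+4\eps^2}{2-6\eps+4\eps^2}=1+O(\eps),\qquad \psi_1(0)=-\tfrac12+O(\eps).
\]
This is where the resonance enters. Without it, $\varkappa$ would tend to $-1$, and the force between the breathers would have the wrong sign.

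\subsection{The ansatz}
Let $Y=\eps(x-L)$, $S=\sech Y$ and $S'=\mathrm dS/\mathrm dY$. Let $\cL_{\rm vac}=\omega^2\partial_\tau^2-\partial_x^2+1$. Denote by $\mathfrak A$ the real span of the functions $S^p\cos n\tau$ with $p\ge\max(n,1)$ and $p\equiv n\bmod 2$.

\begin{lemma}\label{lem:breather}
Let $J=2M+2$. There is $b=\sum_{j=1}^J\eps^jb^{(j)}$ with $b^{(j)}\in\mathfrak A$,
\[
b^{(1)}=c_0S\cos\tau,\qquad c_0=2/\sqrt3,\qquad b^{(2)}=S^2\big(\tfrac13\cos2\tau-1\big),
\]
such that $r_J:=\cL_{\rm vac}b+\frac32b^2+\frac12b^3$ is $\eps^{J+1}$ times a polynomial in $\eps$ whose coefficients belong to $\mathfrak A$ and are divisible by $S^2$.
\end{lemma}
\begin{proof}
The space $\mathfrak A$ is an algebra, and $\partial_Y^2S^p=p^2S^p-p(p+1)S^{p+2}$. At order $\eps^j$, the harmonics $n\ne1$ of $b^{(j)}$ are found by dividing known terms by $1-n^2$. On $\cos\tau$, the operator $\cL_{\rm vac}$ acts as $\eps^2(1-\partial_Y^2)$, so the first harmonic of $b^{(j)}$ is determined at order $\eps^{j+2}$.

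For $j=1$ the equation is $(1-\partial_Y^2)c_0S=\frac32c_0^3S^3$, which holds. For $j\ge2$ it reads $(1-\partial_Y^2-6S^2)b^{(j)}_1=P_j(S)$, where $P_j$ is an odd polynomial divisible by $S^3$, and $P_2=0$. The operator on the left sends $S^p$ to $(1-p^2)S^p+(p-2)(p+3)S^{p+2}$. Hence its range on odd polynomials contains every such $P_j$.
\end{proof}

Thus $b=\eps\tilde cS\cos\tau+O(\eps^2S^2)$ with a constant $\tilde c=c_0+O(\eps^2)$. We take
\[
L=M\eps^{-1}\log(1/\eps)+O(1),\qquad \alpha=4\eps\tilde c\,e^{-\eps L}\simeq\eps^{M+1},
\]
so that $b=\frac\alpha2e^{\eps x}\cos\tau+O(\eps^{-1}\alpha^2e^{2\eps x})$ for $x\ge0$. Let $b^-(\tau,x)=-b(\tau+\pi,-x)$ and
\[
u^0=b+b^-+\alpha\big(\psi_1-\cosh\eps x\big)\cos\tau,\qquad \phi^0=H+u^0 .
\]
By symmetry, $\phi^0$ satisfies \eqref{eq:bc}. With $\cL_0=\omega^2\partial_\tau^2+L_0$, its error in the $\phi^4$ equation is
\begin{equation}\label{eq:e0}
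\begin{aligned}
e^0={}&r_J+\cL_{\rm vac}b^-+\tfrac32\big(H(u^0)^2-b^2\big)+\tfrac12\big((u^0)^3-b^3\big)\\
&-\tfrac32\sech^2(x/2)\big(b+b^--\alpha\cosh(\eps x)\cos\tau\big).
\end{aligned}
\end{equation}
For $\phi=\phi^0+v$, equation \eqref{eq:half} becomes
\begin{equation}\label{eq:v}
\cL_bv+e^0+Q(v)+(g_*+g)(\phi-1)=0,
\end{equation}
where $\cL_b=\cL_0+V_b$, $V_b=3b+\frac32b^2$, and
\[
Q(v)=\big(3Hu^0+\tfrac32(u^0)^2-V_b\big)v+\tfrac32\phi^0v^2+\tfrac12v^3 .
\]

\subsection{Choice of the distance}
Put $c_n=\cos(k_nL+\theta_n)$ for $n\ge2$. The gap between the breathers acts as a cavity, and $c_n=0$ means that it resonates at the $n$th harmonic. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:L}
Given $M$ and $K$, there is $\rho_K>0$ such that for every small $\eps$ there is $L_*=M\eps^{-1}\log(1/\eps)+O(1)$ with the following properties. We have $c_2=0$ at $L=L_*$, and $|c_n|\ge\rho_K$ for $3\le n\le K$ and $|L-L_*|\le\rho_K$.
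\end{lemma}

We may assume $\rho_K\le1$. The two free parameters of the construction are
\begin{equation}\label{eq:box}
L\in[L_*-\rho_K,L_*+\rho_K],\qquad \nu\in[\tfrac12,2],\qquad\text{and we set }\gamma_2=\nu\eps\alpha .
\end{equation}
All estimates below are uniform in $(L,\nu)$.

\section{Linear estimates around the kink and the breather}\label{sec:linear}
In this section we invert $\cL_b$, imposing the boundary condition only on the harmonics $0$ and $1$. We allow complex $x$, because analyticity in $x$ will give decay of $m_n$ in $n$.

\subsection{Function spaces}
For $0\le\sigma\le2\sigma_0\log(1/\eps)$, let
\[
\Sigma=[0,1]\cup\{\Re x\ge1,\ |\Im x|\le\sigma\},\qquad \varrho(x)=e^{-\eps(\Re x-L)_+/4}.
\]
Set $D(x)=\sigma-|\Im x|$ if $\Re x\le L/2$, and $D(x)=0$ otherwise. With the convention $k_0=k_1=0$, define
\[
\|f(x)\|_\beta^2=\sum_{n\ge0}\langle n\rangle^{2\beta}e^{2D(x)k_n}|f_n(x)|^2,\qquad [v]_\beta=\|v\|_\beta+\|\partial_xv\|_{\beta-1}.
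\]
For functions that are holomorphic in the interior of $\Sigma$, continuous up to its boundary and real on $[0,\infty)$, let
\[
\|v\|_{\cX^\beta}=\sup_\Sigma\varrho^{-1}[v]_\beta,\qquad \|f\|_{\cY^\beta}=\sup_\Gamma\int_\Gamma\varrho^{-1}\|f\|_\beta\,|\mathrm dx| ,
\]
where $\Gamma$ runs over the horizontal and vertical segments in $\Sigma$. For $\sigma=0$ these are weighted $L^\infty_xH^\beta_\tau$ and $L^1_xH^\beta_\tau$ norms on the half-line.

Since $\omega n-1\le k_n\le\omega n$, the norm $\|\cdot\|_\beta$ with $\beta>\frac12$ is within a factor $O(e^\sigma)$ of a Banach algebra norm. Multiplication by $e^{\pm i\tau}$ has norm $O(e^{2D})$. For $M$ large, $|S|^{1/4}e^{2D}\le\eps^2$ wherever $\Re x\le L/2$. In $\mathfrak A$, each shift of a harmonic comes with a factor $S$. It follows from \eqref{eq:e0} and the definition of $Q$ that
\begin{equation}\label{eq:e0Q}
\|e^0\|_{\cY^2}\le\eps^{-C}\alpha^2,\qquad \|Q(v)-Q(\tilde v)\|_{\cY^2}\le\eps^{-C}\big(\alpha+\|v\|_{\cX^3}+\|\tilde v\|_{\cX^3}\big)\|v-\tilde v\|_{\cX^3}
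\end{equation}
for $v,\tilde v$ of norm at most $\alpha^{1/2}$. Here every term is bounded pointwise by a multiple of $\varrho^2$.

\subsection{The Green operator of the kink}
Let $\cG_0f$ be the decaying solution of $\cL_0v=f$ with $v_0(0)=v_1'(0)=0$. For $n\ge2$,
\begin{equation}\label{eq:volterra}
v_n(x)=\frac1{2ik_n}\int_x^\infty\big[e(x,k_n)e(x',-k_n)-e(x,-k_n)e(x',k_n)\big]f_n(x')\ud x' .
\end{equation}
For $n=1$, the Green function is $G_1(x,x')=\eps^{-1}\psi_1(x_<)\,e(x_>,i\eps)$. For $n=0$ it is built from $H'$ and $H'\int_0^x(H')^{-2}$, and it is $O(\langle\sigma\rangle e^{-|\Re(x-x')|})$.

\begin{lemma}\label{lem:G0}
For every $\beta$,
\[
\|\Pi^\perp\cG_0f\|_{\cX^{\beta+1}}\lesssim\langle\sigma\rangle\|f\|_{\cY^\beta},\qquad \|\cG_0f\|_{\cX^{\beta+1}}\lesssim\eps^{-1}\|f\|_{\cY^\beta},
\]
and the same bounds hold with $\varrho$ replaced by $1$. Moreover,
\begin{equation}\label{eq:m}
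m_n(\cG_0f)=\int_0^\infty f_n\psi_n\ud x,\qquad \big|(e^{\sigma k_n}m_n(v))_n\big|_\beta\lesssim\|v\|_{\cX^{\beta+1}} .
\end{equation}
\end{lemma}
\begin{proof}
On $\Sigma$ we have $|e(x,\pm k_n)|\lesssim e^{\mp k_n\Im x}$. In the term of \eqref{eq:volterra} containing $e(x',k_n)$, move the path so that it goes vertically from $x$ to the upper edge of $\Sigma$ and then follows that edge. If $x<1$, go first along the real axis to $1$. For the other term, use the lower edge.

On these paths the kernel is $O(n^{-1}e^{-k_n|\Im(x-x')|})$, and its $x$-derivative is at most $O(n)$ times larger. Also $D(x)-D(x')\le|\Im(x-x')|$ and $\varrho(x')\le\varrho(x)$. Minkowski's inequality gives the bound for $n\ge2$. For $n=0,1$ we integrate along the real axis and a vertical segment, using $|G_1|\lesssim\eps^{-1}e^{-\eps|\Re(x-x')|}$. Finally, \eqref{eq:m} follows from Green's formula and from $D(0)=\sigma$.
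\end{proof}

\subsection{Adding the breather}
The potential $V_b$ has size $\eps$ on an interval of length $1/\eps$, so it is not a small perturbation. We remove its leading part with the operator
\[
B=\eps SH^2\,\mathsf B,\qquad \mathsf Be^{in\tau}=\frac{3c_0}2\Big(\frac{e^{i(n+1)\tau}}{1+2n}+\frac{e^{i(n-1)\tau}}{1-2n}\Big).
\]
The operator $\mathsf B$ has order $-1$, and $[\partial_\tau^2,\mathsf B]=-3c_0\cos\tau$. Because of the factor $H^2$, the functions $w$ and $(1+B)w$ have the same Cauchy data at $x=0$. Set $Z=(1+B)(S'\cos\tau)$ and
\[
\cN_\beta(f)=\sup_\Sigma|S|^{1/4}[\cG_0f]_\beta+\big\||S|^{3/4}f\big\|_{\cY^{\beta-1}} .
\]

\begin{proposition}\label{prop:linear}
There is a linear map $f\mapsto(\cG f,\mu)$, independent of $\sigma$ and of $\beta\in[0,3]$, such that $v=\cG f$ solves
\[
\cL_bv=f+\mu Z,\qquad v_0(0)=v_1'(0)=0 .
\]
Writing $v=(1+B)w$, we have
\begin{equation}\label{eq:sharp}
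\|w-\cG_0f\|_{\cX^{\beta+1}}+\eps^{-2}|\mu|\lesssim\cN_\beta(f),\qquad \|\Pi^\perp(w-\cG_0f)\|_{\cX^{\beta+1}}\lesssim\eps\langle\sigma\rangle\cN_\beta(f).
\end{equation}
In particular, $\|\cG f\|_{\cX^\beta}\lesssim\eps^{-1}\|f\|_{\cY^{\beta-1}}$, and for $\sigma=0$,
\begin{equation}\label{eq:mdiff}
|m(\cG f)-m(\cG_0f)|_\beta\lesssim\eps\,\cN_\beta(f).
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: conjugation.} We have $\cL_b(1+B)=(1+B)(\cL_0+\cV)$, where
\[
\cV=(1+B)^{-1}\big([\cL_0,B]+V_b+V_bB\big).
\]
The terms of order $\eps$ cancel, except for terms containing $1-H^2$ or a derivative of $H$. These are $O(\eps^3|S|^{3/4})$. Therefore
\[
\cV w=\eps^2\Big[\big(3b^{(2)}+\tfrac32(b^{(1)})^2\big)w+3Sb^{(1)}\mathsf Bw-2S'\mathsf B\partial_xw\Big]+O\big(\eps^3|S|^{3/4}[w]_\beta\big)
\]
in the norm $\|\cdot\|_\beta$. For $w=w_1\cos\tau$, the first harmonic of the bracket is $(-\frac52+\frac32-5)S^2w_1=-6S^2w_1$. Thus
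\begin{equation}\label{eq:V}
\|\cV w\|_\beta\lesssim\eps^2|S|^{3/4}[w]_\beta,\qquad |(\cV w)_1+6\eps^2S^2w_1|\lesssim\eps^2|S|^{3/4}\big([\Pi^\perp w]_\beta+\eps[w]_\beta\big).
\end{equation}

\emph{Step 2: the first harmonic.} We claim that there is a linear map $z\mapsto(\zeta,\mu')$ such that
\begin{equation}\label{eq:zeta}
\zeta=\eps^2G_1\big(6S^2\zeta+S^{1/2}z+\mu'S'\big),\qquad \sup_\Sigma\varrho^{-1}(|\zeta|+|\partial_x\zeta|)+|\mu'|\lesssim\sup_\Sigma|z| .
\end{equation}
Consider first real $x$. We have $\eps G_1=\frac12e^{-|Y-Y'|}+O(e^{-\eps\max(x,x')})$. In the variable $Y$, and after extension by zero, the operator $\eps^2G_1S^{1/2}$ therefore converges in norm on $L^\infty(\R)$ to the compact operator $(1-\partial_Y^2)^{-1}S^{1/2}$.

Add the condition $\int\zeta SS'\ud Y=0$. The limit system is then Fredholm of index zero. It is injective, since the kernel of $1-\partial_Y^2-6S^2$ is spanned by $S'$. So the system is uniformly invertible for small $\eps$, and the weighted bound follows from the equation. The solution extends to $\Sigma$ by solving \eqref{eq:zeta} along vertical segments, whose contribution has norm $O(\eps\sigma)$.

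\emph{Step 3: the full system.} Let $f'=(1+B)^{-1}f$. Since $\|f'-f\|_{\cY^\beta}\lesssim\eps\cN_\beta(f)$, Lemma~\ref{lem:G0} shows that $\cG_0(f'-f)$ satisfies the bounds in \eqref{eq:sharp}. We look for $w=\cG_0f'+\tilde w$ with
\[
\tilde w=\cG_0(-\cV w+\mu S'\cos\tau).
\]
For the first harmonic we use Step~2, with $\eps^2S^{1/2}z=-(\cV w)_1-6\eps^2S^2\tilde w_1$ and $\mu=\eps^2\mu'$. By \eqref{eq:V} and $\int\varrho^{-1}|S|^{1/2}|\mathrm dx|\lesssim\eps^{-1}$, this gives a linear fixed point problem with the bounds
\begin{align*}
\|\Pi^\perp\tilde w\|_{\cX^{\beta+1}}&\lesssim\eps\langle\sigma\rangle\big(\cN_\beta(f)+\|\tilde w\|_{\cX^\beta}\big),\\
\|\tilde w_1\cos\tau\|_{\cX^{\beta+1}}+|\mu'|&\lesssim\cN_\beta(f)+\|\Pi^\perp\tilde w\|_{\cX^\beta}+\eps\|\tilde w\|_{\cX^\beta}.
\end{align*}
The square of the linear part has norm $O(\eps\langle\sigma\rangle)$. The Neumann series converges and gives \eqref{eq:sharp}. The last two assertions follow from Lemma~\ref{lem:G0}.
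\end{proof}

For $\sigma=0$ and $\beta>3$, the identity $v=\cG_0(f+\mu Z-V_bv)$ gives $\|\cG f\|_{\cX^\beta}\le\eps^{-C}\|f\|_{\cY^{\beta-1}}$ by induction, with $C$ depending on $\beta$. Higher $x$-derivatives are recovered from the equation.

\section{Control of the low harmonics}\label{sec:low}
We now change the potential near the peak value $A=b(0,L)\simeq\eps$ of the breather. The result is an approximate solution whose error is an arbitrarily high power of $\eps$.

\subsection{The controls}
For $2\le n\le K$, let $\chi_n$ be a smooth function that equals $1$ near $\sqrt{n^2-1}$ and is supported within distance $\frac18$ of this point. Let $\mathsf G_n(s^2+y^2)$ be the radial function on $\R^2$ whose Fourier transform is $\pi\chi_n(|\cdot|)$. By the Paley--Wiener theorem, $\mathsf G_n$ is entire and
\begin{equation}\label{eq:PW}
|\mathsf G_n(r^2)|\lesssim_j\langle r\rangle^{-j}e^{(k_n+1/4)|\Im r|}\qquad\text{for all }j .
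\end{equation}
With $\lambda=c_0\eps^3/2$, define $g_n(\zeta)$ as $\eps^{-1}\mathsf G_n((A-\zeta)/\lambda)$ minus its first order Taylor polynomial at $\zeta=0$. The coefficients of that polynomial are $O(\eps^\infty)$. Let $v^{(n)}=\cG(g_n(b))$.

\begin{lemma}\label{lem:controls}
\begin{enumerate}
\item There is $C_0$, independent of $\sigma_0$, such that
\[
\|g_n(b)\|_{\cY^2}\lesssim\eps^{-C_0}e^{(k_n+1/4)\sigma}.
\]
The map $u\mapsto g_n(u)$ is Lipschitz from $\{\|u-b\|_{\cX^3}\le\alpha^{1/2}\}$ to $\cY^2$, with constant $\eps^{-C}e^{\sigma k_n}$.
\item We have $|(m_{n'}(v^{(n)})-c_n\delta_{nn'})_{n'}|_{5/4}=o(1)$.
\item On $\T\times[0,L/2]$, every derivative of $v^{(n)}$ is $O(1)$. For $\log(1/\alpha)\le x\le L/4$,
\[
\Pi^\perp v^{(n)}=k_n^{-1}\sin(k_n(x-L))\cos n\tau+o(1)
\]
in $H^1(\T)$, and the $x$-derivative of the remainder is $o(1)$ in $L^2(\T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
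Put $y=x-L$, $s=\tau/\eps$ and $z=(A-b)/\lambda$. For real $y$,
\[
z=2\eps^{-2}(1-S\cos\tau)(1+O(\eps))\ge0,\qquad |\partial_y^2z|\le2+O(\eps),\qquad |\partial_y^3z|\lesssim\eps .
\]

(1) Since $z\ge0$, these bounds give $|\partial_yz|^2\le(4+O(\eps))z$. Let $z'$ be within distance $1$ of $z(\tau,y+i\eta)$, where $|\eta|\le\sigma$. By Taylor's formula,
\[
\Re z'\ge z-\sigma^2-2,\qquad |\Im z'|\le2\sigma(1+O(\eps))\sqrt z+2 .
\]
Hence $(\Im z')^2\le4(\sigma+2)^2(\Re z'+(\sigma+2)^2)$, which means $|\Im\sqrt{z'}|\le\sigma+2$. By \eqref{eq:PW},
\[
|g_n(\zeta)|\lesssim\eps^{-1}\lambda^{-2}e^{(k_n+1/4)\sigma}|\zeta|^2
\]
on the $\lambda/2$-neighborhood of the range of $b$ on $\T\times\Sigma$. Cauchy's estimates give (1) in the region $\Re x>L/2$, where $D=0$. In the region $\Re x\le L/2$, both $b$ and $u$ are $o(\lambda)$ in the algebra norm. There we expand $g_n$ in its Taylor series at $0$, using $g_n=O(\eps^\infty)$ on $|\zeta|\le\lambda/2$.

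(2) Take $\sigma=0$ and $f=g_n(b)$. We have $z\gtrsim\min(s^2+y^2,\eps^{-2})$, and $z=s^2+y^2+O(\eps\langle(s,y)\rangle^4)$ together with its derivatives. Hence
\[
\eps f=\mathsf G_n(s^2+y^2)+R,\qquad \iint\langle y\rangle|\partial_{s,y}^jR|\ud s\ud y\lesssim_j\eps,
\]
and $f=O(\eps^\infty S^2)$ for $|y|\ge1/\eps$. It follows that
\begin{equation}\label{eq:diag}
\int f_{n'}e^{\pm ik_{n'}y}\ud y=\chi_n\big(|(\eps n',k_{n'})|\big)+O(\eps n'^{-3})=\delta_{nn'}+O(\eps n'^{-3}),\qquad n'\ge2 .
\end{equation}
Since $\chi_n$ vanishes near $0$, we also get $\int f_1\ud y=O(\eps)$, while $\int\langle y\rangle|f_1|\ud y\lesssim1$. For $x'\ge L/2$ we have $|\partial_{x'}G_1|\lesssim1$. Thus $G_1f_1=O(1)$, and its derivative is $O(1)$ by its differential equation.

By scaling, $\|f\|_{\cY^{-1}}\lesssim1$ and $\|f\|_{\cY^{1/4}}\lesssim\eps^{-3/4}$. Therefore
\[
\cN_0(f)\lesssim1,\qquad \cN_{5/4}(f)\lesssim\eps^{-3/4}.
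\]
Now (2) follows from \eqref{eq:mdiff}, \eqref{eq:m} and \eqref{eq:diag}.

(3) The asymptotic formula follows from \eqref{eq:volterra}, \eqref{eq:diag} and \eqref{eq:sharp} with $\beta=\frac54$. By \eqref{eq:sharp} with $\beta=0$, we have $[v^{(n)}]_0\lesssim1$. Part (1) with $\sigma=\log(1/\eps)$ shows that on $[0,L/2]$ the harmonics of index $n'\ge n+C$ are $O(e^{-n'})$. So all $\tau$-derivatives of $v^{(n)}$ and $\partial_xv^{(n)}$ are $O(1)$ there. The equation gives the other derivatives.
\end{proof}

\subsection{The approximate solution}
Fix $\sigma_0=4(C_0+3)$. In the rest of this section $\sigma=\sigma_0\log(1/\eps)$.

\begin{proposition}\label{prop:approx}
There are $v^\circ\in\cX^3$ and real numbers $\gamma_3,\dots,\gamma_K$ such that
\begin{equation}\label{eq:approx}
v^\circ=-\cG\Big[e^0+Q(v^\circ)+\sum_{n=2}^K\gamma_ng_n(u^0+v^\circ)\Big],\qquad m_n(v^\circ)=0\quad(3\le n\le K).
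\end{equation}
They satisfy $\|v^\circ\|_{\cX^3}\le\eps^{-C}\alpha$, $\gamma_n=o(\eps\alpha)$ for $3\le n\le K$, and
\begin{equation}\label{eq:tail}
\big|(m_n(v^\circ))_{n\ge3}\big|_2\le\eps^{K}.
\end{equation}
The numbers $\gamma_n$ depend continuously on $(L,\nu)$.
\end{proposition}
\begin{proof}
Consider the matrix $\mathsf M=(m_{n'}(v^{(n)}))_{3\le n',n\le K}$. By Lemma~\ref{lem:controls}(2), it equals $\operatorname{diag}(c_n)+o(1)$. For $n'>n$, use Lemma~\ref{lem:controls}(1), Proposition~\ref{prop:linear} and \eqref{eq:m} on the strip of half-width $2\sigma$. Since $k_{n'}-k_n\ge\omega$,
\[
e^{\sigma(k_{n'}-k_n)}|\mathsf M_{n'n}|\lesssim\eps^{-C_0-1}e^{\sigma(1/2-(k_{n'}-k_n))}\le\eps^{-C_0-1}e^{-\sigma/4}=o(1).
\]
Hence $\mathsf M=\operatorname{diag}(c_n)+o(1)$ also in the norm $\|\gamma\|=\sum_{n\ge3}e^{\sigma k_n}|\gamma_n|$. By Lemma~\ref{lem:L}, its inverse is bounded in this norm.

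Given $(v,\gamma)$, set
\[
F=e^0+\gamma_2g_2(b)+Q(v)+\sum_{n=2}^K\gamma_n\big(g_n(u^0+v)-g_n(b)\big),
\]
and define
\[
\tilde\gamma=-\mathsf M^{-1}(m_n(\cG F))_{3\le n\le K},\qquad \tilde v=-\cG F-\sum_{n=3}^K\tilde\gamma_nv^{(n)} .
\]
The linear map $F\mapsto(\tilde v,\tilde\gamma)$ has norm at most $\eps^{-C}$. By \eqref{eq:e0Q} and Lemma~\ref{lem:controls}(1), the map $(v,\gamma)\mapsto(\tilde v,\tilde\gamma)$ is a contraction on a ball $\|v\|_{\cX^3}+\|\gamma\|\le\eps^{-C}\alpha$, once $M$ is large. Its fixed point solves \eqref{eq:approx}.

At the fixed point, $F=\gamma_2g_2(b)+O(\eps^{-C}\alpha^2)$. So Lemma~\ref{lem:controls}(2) gives $\gamma_n=o(\gamma_2)$ for $n\ge3$. The bound \eqref{eq:tail} follows from \eqref{eq:m}, since only the indices $n>K$ contribute. The iterates depend continuously on $(L,\nu)$ on the real axis and converge uniformly, which gives the last assertion.
\end{proof}

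We now cut off the controls. Let $\bar g_n=\bar\chi g_n$, where $\bar\chi=1$ on $[\frac34A,A+\lambda]$, $\bar\chi$ is supported in $[\frac12A,A+2\lambda]$, and $|\bar\chi^{(j)}|\lesssim\lambda^{-j}$. By \eqref{eq:PW},
\begin{equation}\label{eq:gbar}
\|\bar g_n\|_{C^j}\lesssim\eps^{-1-3j}.
\end{equation}
On $[-2A,\frac45A]$, the function $g_n$ and its derivatives are $O(\eps^\infty)$. Where $u^0+v^\circ\ge\frac12A$, we have $1-H=O(\eps^\infty)$. So, on the real axis, replacing $g_n(u^0+v^\circ)$ by $\bar g_n(\phi^0+v^\circ-1)$ in \eqref{eq:approx} creates an error $O(\eps^\infty)$ in $\cY^2$.

\section{Control of the high harmonics}\label{sec:high}
From now on $\sigma=0$. We add a control at distance about $\alpha$ from the vacuum, and we show that the linearized boundary mismatch has a tame right inverse.

\subsection{The nonlinear map}
Let $x_*=\log(2/\alpha)$ and $\tilde x=x-x_*$. For bounded $\tilde x$, the function $(\phi^0-1)/\alpha$ is close to $\cos\tau-e^{-\tilde x}$. For $0<\ell<1$, the level curve $\tilde x=-\log(\cos\tau-\ell)$ of this model is strictly convex. The minimum $\xi^0(\ell)$ of $\tilde x+\tau$ on the curve has positive derivative and tends to $\infty$ as $\ell\to1$.

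Fix compact intervals $I'\subset\operatorname{int}I\subset(0,1)$ such that $\xi^0(I')$ is longer than $2\pi$. Fix a smooth function $\chi_I$ supported in $I$ and equal to $1$ on $I'$. Fix also a smooth $\chi_0$, supported in the interior of $\xi^0(I')$, with $\sum_{j\in\Z}\chi_0(\cdot+2\pi j)=1$.

The unknown is $q=(\eta_3,\dots,\eta_K,h)$, with norms $\|q\|_s=\sum|\eta_n|+\|h\|_{H^s(\R)}$. It defines
\begin{equation}\label{eq:gq}
g_q(z)=\gamma_2\bar g_2(z)+\sum_{n=3}^K(\gamma_n+\eta_n)\bar g_n(z)+(\chi_Ih)(z/\alpha).
\end{equation}
Let $d=100$; we make no effort to count derivatives sharply. We assume that $q$ is smooth and that
\begin{equation}\label{eq:ball}
\|q\|_d\le\alpha^d,\qquad \|g_*\|_{C^d}\le\alpha^d .
\end{equation}
By \eqref{eq:e0Q} and \eqref{eq:gbar}, the equation
\begin{equation}\label{eq:vq}
v=-\cG\big[e^0+Q(v)+(g_*+g_q)(\phi^0+v-1)\big]
\end{equation}
is a contraction on a ball of radius $\eps^{-C}\alpha$ in $\cX^3$. Denote its solution by $v(q)$, and put
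\[
\phi=\phi^0+v(q),\qquad U=(\phi-1)/\alpha,\qquad \cF(q)=-\big(m_n(v(q))\big)_{n\ge3}.
\]
Then $\phi$ solves \eqref{eq:half} up to a multiple of $Z$, and it satisfies \eqref{eq:bc} for $n=0,1$. Comparing \eqref{eq:vq} with \eqref{eq:approx} and using \eqref{eq:tail}, we get
\begin{equation}\label{eq:F0}
|\cF(0)|_{5/4}\le2\eps^K+\eps^{-C}\|g_*\|_{C^d}.
\end{equation}

In \eqref{eq:vq}, the bracket equals $\sum_n\gamma_ng_n(b)+O(\eps^{-C}\alpha^2\varrho^2)$. Raising the regularity one derivative at a time gives
\begin{equation}\label{eq:vexp}
v(q)=-\sum_{n=2}^K\gamma_nv^{(n)}+O(\eps^{-C}\alpha^2\varrho),
\end{equation}
with $20$ derivatives. By Lemma~\ref{lem:controls}(3) and $\gamma_n=o(\gamma_2)$, we obtain for $j\le20$
\begin{equation}\label{eq:vbounds}
|\partial^jv|\le\eps^{-C}\alpha\varrho\quad\text{on }\T\times[0,\infty),\qquad |\partial^jv|\le C_1\eps\alpha\quad\text{on }\T\times[0,L/2],
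\end{equation}
where $C_1$ does not depend on $K$.

For high derivatives, crude bounds are enough. We write $\Lambda_s$ for any quantity of the form $C'\eps^{-C_s}$. Here $C_s$ may depend on $s$ and $M$ but \emph{not on $K$}, while $C'$ may also depend on $K$ and on $\|g_*\|_{C^{s+d}}$. Let $\cH^s=e^{-\eps x/8}H^s(\T\times\R_+)$. By the formulas for $\cG_0$ and the equation, $\cG_0$ maps $\cH^s$ to $\cH^{s+1}$ with norm at most $\Lambda_s$. Apply $\cG_0$ to the differential equation for $v$, use Moser's composition inequality, and argue by induction on $s$. This gives
\begin{equation}\label{eq:tame}
\|v(q)\|_{\cH^s}+\|U\|_{C^s}+|\cF(q)|_s\le\Lambda_s(1+\|q\|_{s+5}).
\end{equation}
Differentiating the contraction \eqref{eq:vq} twice with respect to $q$ gives, as long as $q$ and $q+\dot q$ satisfy \eqref{eq:ball},
\begin{equation}\label{eq:C2}
|\cF'(q)\dot q|_{5/4}\le\Lambda_0\|\dot q\|_d,\qquad |\cF(q+\dot q)-\cF(q)-\cF'(q)\dot q|_{5/4}\le\Lambda_0\|\dot q\|_d^2 .
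\end{equation}

The goal of this section is the following proposition.

\begin{proposition}\label{prop:inverse}
For $K$ large and $\eps$ small, $\cF'(q)$ has a right inverse $\cR(q)$ such that, for integers $s\ge0$,
\[
\|\cR(q)r\|_0\lesssim|r|_{5/4},\qquad \|\cR(q)r\|_s\le\Lambda_s\big(|r|_{s+2}+\|q\|_{s+50}|r|_{5/4}\big).
\]
For fixed $r$, $\cR(q)r$ depends continuously on $(q,L,\nu)$.
\end{proposition}

\subsection{Integrals along level curves}
Let $h$ be supported in $I$ and let $f=h(U)$. By the coarea formula, for $n\ge2$,
\[
\cA_n(h):=\int_0^\infty f_ne^{ik_nx}\ud x=\frac1\pi\int_Ih(\ell)\,\cI_n(\ell)\ud\ell,\qquad \cI_n(\ell)=\int_{\{U=\ell\}}e^{i(k_nx+n\tau)}\frac{\mathrm d\mathsf s}{|\nabla U|},
\]
where $\mathsf s$ is arclength. Put $X=\eps(x-2L)$. We split $\cI_n$ and $\cA_n$ into three parts by a smooth partition of unity in $x$. The inner part is supported in $\tilde x\le x_0+1$, where $x_0$ is a large absolute constant. The outer part is supported in $X\ge-2$. The middle part is supported in $\{\tilde x\ge x_0,\ X\le-1\}$. The transitions take place on scale $1$ in $\tilde x$ and in $X$, respectively.

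\begin{lemma}\label{lem:level}
For $\ell\in I$ and $n\ge2$,
\begin{gather*}
\cI_n^{\rm in}=n^{-1/2}e^{i(k_nx_*+n\xi(\ell)+\pi/4)}\big(\sa(\ell)+n^{-1}\sa_n(\ell)\big),\qquad |\cI_n^{\rm mid}|\lesssim n^{-3},\\
\cI_n^{\rm out}=(\eps k_n)^{-1/2}e^{ik_n\tilde\xi(\ell)/\eps}\,\tilde\sa_n(\ell).
\end{gather*}
Here $\sa>0$, $\xi=\xi^0+o(1)$ and $\tilde\xi=-\log(2\ell)+o(1)$ in $C^5(I)$, and $\sa,1/\sa,\sa_n,\tilde\sa_n$ are bounded in $C^5(I)$. These bounds are uniform in $n$, $\eps$ and $K$. The $C^s$ norms of all these functions, as well as $n^s|\cI_n^{\rm mid}|$, are at most $\Lambda_s(1+\|q\|_{s+30})$.
\end{lemma}
\begin{proof}
\emph{Inner part.} Here $U\in I$ forces $\tilde x$ to be bounded, and $U=\cos\tau-e^{-\tilde x}+O(\eps)$ in $C^{20}$ by \eqref{eq:vbounds}. The level curve is a graph over $\tau$. On it, $\omega\tilde x+\tau$ is strictly convex and has a minimum value $\xi(\ell)$, attained where the cutoff equals $1$. Write
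\[
k_nx+n\tau=k_nx_*+n(\omega\tilde x+\tau)+(k_n-n\omega)\tilde x,\qquad k_n-n\omega=O(1/n),
\]
and apply stationary phase with large parameter $n$.

\emph{Outer part.} Here $U\in I$ forces $X$ to be bounded. Since $\varrho\simeq\eps^{M/4}$ there, \eqref{eq:vbounds} gives $U=\frac12e^{-X}\cos\tau+o(1)$ in $C^{20}$ with respect to $(\tau,X)$. The level curve is the graph $X=\log(\cos\tau/2\ell)+o(1)$. On it, $X+\eps\tau/\omega$ is strictly concave, with a maximum value $\tilde\xi(\ell)$. Write
\[
k_nx+n\tau=2k_nL+\frac{k_n}\eps\Big(X+\frac{\eps\tau}\omega\Big)+\Big(n-\frac{k_n}\omega\Big)\tau .
\]
The last term is bounded with all its derivatives. Stationary phase with parameter $k_n/\eps$, together with $\mathrm dx=\eps^{-1}\mathrm dX$, gives the formula.

\emph{Middle part.} Let $a(x)=\alpha^{-1}\eps\tilde cS+\frac12e^{-\eps x}$. In this region
\[
a\ge1-o(1),\qquad |\partial_x^ja|\lesssim\eps a\quad(j\ge1),\qquad \int a^{-1}\ud x\lesssim\eps^{-1}.
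\]
By \eqref{eq:vbounds}, $U=a(\cos\tau+\mathsf r)$ with $|\partial^j\mathsf r|\lesssim\eps+e^{-\tilde x}$ for $j\le20$. For $x\ge L/2$ this uses $\varrho/a\lesssim\eps^{M/4}$. Since $\max I<1$, the level set consists of two graphs $\tau=\pm T(x,\ell)$, with
\[
|\partial_\ell T|\simeq a^{-1},\qquad |\partial_x^jT|+a|\partial_x^j\partial_\ell T|\lesssim\eps+e^{-\tilde x}\quad(1\le j\le5).
\]
The measure on these graphs is $|\partial_\ell T|\ud x$, and $|k_n\pm n\partial_xT|\ge n/2$. Integrate by parts three times in $x$. Each resulting term is at most $n^{-3}$ times a multiple of $(\eps+e^{-\tilde x})/a$, and this function has integral $O(1)$.

\emph{High derivatives.} The graphs, the critical points and the Morse coordinates are obtained from $U$ by the implicit function theorem and by composition. These operations are tame, and stationary phase loses a fixed number of derivatives. For the middle part we integrate by parts $s$ times. The last assertion then follows from \eqref{eq:tame}.
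\end{proof}

Lemma~\ref{lem:ortho}, applied in the variables $\xi$ and $\tilde\xi$, now gives
\begin{equation}\label{eq:Aparts}
|\cA^{\rm out}(h)|_{5/4}\lesssim\eps^{1/4}\|h\|_{H^{3/4}},\qquad |\cA^{\rm mid}(h)|_{9/4}+|\cA^{\rm rem}(h)|_{9/4}\lesssim\|h\|_{H^{3/4}},
\end{equation}
where $\cA^{\rm rem}$ is the contribution of $\sa_n$. The constants do not depend on $K$.

We next check that the breather hardly changes the radiation produced by $h$.

\begin{lemma}\label{lem:scatter}
For $h$ supported in $I$ and $f=h(U)$,
\[
\|f\|_{\cY^{1/4}}\le\eps^{-C}\alpha^{-1/4}\|h\|_{H^{3/4}},\qquad \big|\big(m_n(\cG f)-\Re(e^{i\theta_n}\cA_n(h))\big)_n\big|_{5/4}\lesssim\eps\|h\|_{H^{3/4}} .
\]
\end{lemma}
\begin{proof}
Normalize $\|h\|_{H^{3/4}}=1$. In the middle region, $|\partial_\tau U|\simeq a$ on the support of $f$. Interpolation between $L^2$ and $H^1$ gives $\|f(x)\|_{1/4}\lesssim a^{-1/4}$ there. In the other two regions, $U$ is a uniform submersion in the variables $(\tau,\tilde x)$ and $(\tau,X)$. Hence $\int\|f\|_{1/4}\ud x\lesssim\eps^{-1}$. The first bound follows, since $f$ is supported in $x\le2L+O(1/\eps)$.

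Replacing $\psi_n$ by $\cos(k_nx+\theta_n)$ in \eqref{eq:m} costs $O(\alpha/\eps)$, because $e^{-x}\lesssim\alpha$ on the support of $f$. By \eqref{eq:mdiff}, it remains to prove $\cN_{5/4}(f)\lesssim1$. Using cutoffs on scale $L$, write $f=f^{\rm l}+f^{\rm c}+f^{\rm r}$, with supports in
\[
\{x\le\tfrac34L\},\qquad [\tfrac12L,\tfrac32L],\qquad \{x\ge\tfrac54L\}.
\]
On the central interval $a\gtrsim\eps^{-M/2}$, so $\int\|f^{\rm c}\|_{1/4}\ud x\lesssim L\eps^{M/8}$. On the other two supports, $S^{1/4}\lesssim\eps^{M/16}$. The harmonics $0$ and $1$ of $\cG_0f^{\rm l}$ and $\cG_0f^{\rm r}$ decay at least like $e^{-\eps\,\mathrm{dist}}$ away from these supports. By \eqref{eq:volterra}, the harmonics $n\ge2$ of $\cG_0f^{\rm l}$ vanish for $x>\frac34L$. For $M$ large, all these contributions to $\cN_{5/4}(f)$ are $o(1)$, and so is $\|S^{3/4}f\|_{\cY^{1/4}}$.

There remain the harmonics $n\ge2$ of $\cG_0f^{\rm r}$ in $x\le\frac54L$. They are free waves with amplitudes $k_n^{-1}\int f^{\rm r}_ne(x',\pm k_n)\ud x'$. The proof of \eqref{eq:Aparts} is unchanged by the additional cutoff, so these waves are bounded in $[\cdot]_{5/4}$.
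\end{proof}

\subsection{Proof of Proposition~\ref{prop:inverse}}
Given $r=(r_n)_{n\ge3}$, define $\dot q=\mathcal Pr$ by
\begin{gather*}
\dot\eta_n=r_n/c_n\quad(3\le n\le K),\\
\dot h(\ell)=\frac{\xi'(\ell)\,\chi_0(\xi(\ell))}{\sa(\ell)}\sum_{n>K}n^{1/2}r_n\cos\big(n\xi(\ell)+k_nx_*+\theta_n+\tfrac\pi4\big).
\end{gather*}
The function $\dot h$ is supported in $I'$, and $\|\dot h\|_{H^{3/4}}\lesssim|r|_{5/4}$ uniformly in $K$. Since the translates of $\chi_0$ add up to $1$, the leading term of $\cI_n^{\rm in}$ contributes exactly $r_n$ to $\Re(e^{i\theta_n}\cA_n(\dot h))$ if $n>K$, and it contributes $0$ if $n\le K$. Write $\cF'(q)\mathcal P=1+\cE$.

\emph{The estimate in $|\cdot|_{5/4}$.} The derivative of $v(q)$ in the direction $\dot q$ solves
\[
\dot v=-\cG\Big[\sum_{n=3}^K\dot\eta_n\bar g_n(\phi-1)+\dot h(U)+\tilde V\dot v\Big],\qquad \tilde V=W_{g_*+g_q}''(\phi)-W_0''(H)-V_b .
\]
We have $\tilde V=O(\eps^{-C}\alpha\varrho)$ and $\bar g_n(\phi-1)=g_n(b)+O(\eps^{-C}\alpha\varrho^2)$, with three derivatives. By Proposition~\ref{prop:linear} and the first bound in Lemma~\ref{lem:scatter}, the contribution of $\tilde V\dot v$ to $\cE$ is $O(\eps^{-C}\alpha^{3/4})$.

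Split $r=r^{\rm lo}+r^{\rm hi}$ at $n=K$. Lemma~\ref{lem:controls}(2), Lemma~\ref{lem:scatter} and \eqref{eq:Aparts} give
\begin{gather*}
|\cE r^{\rm lo}|_{5/4}=o(1)|r^{\rm lo}|_{5/4},\qquad |(\cE r^{\rm hi})^{\rm lo}|_{5/4}\le C_2|r^{\rm hi}|_{5/4},\\
|(\cE r^{\rm hi})^{\rm hi}|_{5/4}\le\big(C_2/K+o(1)\big)|r^{\rm hi}|_{5/4},
\end{gather*}
with $C_2\ge1$ independent of $K$. Take $K\ge8C_2$. For small $\eps$, the operator $\cE$ has norm at most $\frac12$ for the equivalent norm $(4C_2)^{-1}|r^{\rm lo}|_{5/4}+|r^{\rm hi}|_{5/4}$.

\emph{The estimate in $|\cdot|_s$.} We claim that for all integers $s\ge2$,
\begin{equation}\label{eq:high}
|\cE r|_s\le\tfrac12|r|_s+\Lambda_s(1+\|q\|_{s+50})|r|_{5/4},
\end{equation}
with one choice of $\eps$ for all $s$. Call a term \emph{admissible} if it is bounded by
\[
\rho\,|r|_s+\rho^{-C_s}\Lambda_s(1+\|q\|_{s+50})|r|_{5/4}\qquad\text{for every }\rho\in(0,1).
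\]
By interpolation and Young's inequality, $\Lambda_s|r|_{s-1/2}$ is admissible. So is every term of a tame product estimate in which $r$ appears with at most $s-\frac12$ derivatives.

We have
\[
\cF'(q)\dot q=m\Big(\cG_0\Big[\sum\dot\eta_n\bar g_n(\phi-1)+\dot h(U)+(V_b+\tilde V)\dot v+\dot\mu Z\Big]\Big),\qquad |\dot\mu|\le\Lambda_0|r|_{5/4},
\]
and $|m(\cG_0F)|_s\le\Lambda_s\|F\|_{\cH^s}$. The terms with $\dot\eta_n$ and $\dot\mu$ are admissible by \eqref{eq:tame}.

On the support of $\dot h(U)$ we have $|\nabla U|\gtrsim\eps$. Hence $\|\dot h(U)\|_{\cH^{s-1}}$ is bounded by $\Lambda_s\|\dot h\|_{H^{s-1}}$ plus tame terms, and it is admissible because $\dot h$ has half a derivative less than $r$. Since $\cG_0$ gains one derivative, $\|\dot v\|_{\cH^s}$ is admissible, and so is the term with $\dot v$.

In $m(\cG_0\dot h(U))$, the remainder of $\psi_n$ and the part $\cA^{\rm rem}$ gain a factor $n^{-1}$, and $\cA^{\rm mid}$ is smoothing. By Lemmas~\ref{lem:level} and~\ref{lem:ortho}, these three terms are admissible.

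Finally, integrate by parts $s-1$ times in $\cA^{\rm out}$, in the variable $\tilde\xi$. Each step gains $\eps/k_n$. All terms are admissible except the one in which every derivative falls on the trigonometric series in $\dot h$. That term carries the factor $(\mathrm d\xi/\mathrm d\tilde\xi)^{s-1}$, whose $C^1$ norm is at most $C_3^{s-1}$, with $C_3$ independent of $s$ and $\eps$. By Lemma~\ref{lem:ortho} with $\beta=\frac12$, this term is at most $C_4(C_4\eps)^{s-1}|r|_s\le\frac14|r|_s$, again with $C_4$ independent of $s$ and $\eps$. This proves \eqref{eq:high}.

By induction, $|\cE^jr|_s\le2^{-j}|r|_s+j2^{-j}\Lambda_s(1+\|q\|_{s+50})|r|_{5/4}$. So $\cR(q)=\mathcal P\sum_{j\ge0}(-\cE)^j$ is well defined and satisfies the stated bounds. Each term of the series depends continuously on the parameters, and the series converges uniformly. \qed

\section{Closing the argument}\label{sec:closing}
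\subsection{Cancelling all harmonics \texorpdfstring{$n\ge3$}{}}
\begin{lemma}\label{lem:NM}
Let $K$ be large and $\eps$ small. There are $N_*$ and $\delta_*>0$ such that, if $\|g_*\|_{C^{N_*}}\le\delta_*$, then $\cF(q)=0$ has a smooth solution with $\|q\|_{d+N+1}\le\alpha^{d+N+1}$. It depends continuously on $(L,\nu)$, and each norm $\|q\|_s$ is bounded in terms of a finite number of derivatives of $g_*$.
\end{lemma}
\begin{proof}
We follow the scheme of \cite{Mos,SR}, keeping track of the constants. By Proposition~\ref{prop:inverse} and \eqref{eq:tame},
\[
\|\cR(q)\cF(q)\|_s\le\Lambda_s(1+\|q\|_{s+d}).
\]
Let $p=4d+N+10$, $s_*=2p+3d$ and $N_*=s_*+2d$. Choose $C_*$ so large that $\Theta_0=\eps^{-C_*}$ exceeds $\eps^{-1}(\Lambda_0+\Lambda_{s_*}+\alpha^{-d-N-1})$ when $\|g_*\|_{C^{N_*}}\le1$. The exponent $C_*$ depends on $M$ and $N$, but not on $K$. We now fix $K>pC_*$, and we take $\delta_*$ so small that \eqref{eq:ball} holds for $g_*$ and \eqref{eq:F0} gives $|\cF(0)|_{5/4}\le\Theta_0^{-p}$.

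Let $\Theta_{j+1}=\Theta_j^{3/2}$, and let $\mathsf S_j$ truncate $h$ to frequencies at most $\Theta_j$. Define
\[
q_0=0,\qquad q_{j+1}=q_j-\mathsf S_j\cR(q_j)\cF(q_j).
\]
We prove by induction that
\[
E_j:=|\cF(q_j)|_{5/4}\le\Theta_j^{-p},\qquad B_j:=1+\|q_j\|_{s_*+d}\le\Theta_j^{2d+2}.
\]
These bounds give $\|q_{j+1}-q_j\|_{d+N+1}\le\Theta_j^{d+N+2-p}\le\Theta_j^{-2}$. So the iterates stay in the ball $\|q\|_{d+N+1}\le\Theta_0^{-1}$, where \eqref{eq:ball} holds. Next, $B_{j+1}\le\Theta_j^{d+1}B_j\le\Theta_{j+1}^{2d+2}$. By \eqref{eq:C2},
\[
E_{j+1}\lesssim\Lambda_0\Theta_j^{2d}E_j^2+\Lambda_0\Lambda_{s_*}\Theta_j^{d-s_*}B_j ,
\]
and hence $E_{j+1}\le\frac12\Theta_j^{2d+3-2p}+\frac12\Theta_j^{3d+4-s_*}\le\Theta_{j+1}^{-p}$. This closes the induction. The iterates converge uniformly in $(L,\nu)$ to a solution.

For any $s$, the inequality $1+\|q_{j+1}\|_{s+d}\le\Theta_j^{d+1}(1+\|q_j\|_{s+d})$ holds once $\Theta_j$ is large compared with $\Lambda_s$. Hence $\|q_{j+1}-q_j\|_s\lesssim_s\Theta_j^{3d+3}$. Interpolating with $\|q_{j+1}-q_j\|_0\le\Theta_j^{1-p}$ gives convergence in $\|\cdot\|_{s/2}$, with a bound depending only on $\Lambda_s$ and $\Theta_0$.
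\end{proof}

\subsection{The balance of forces}
\begin{proof}[Proof of Proposition~\ref{prop:one}]
For each $(L,\nu)$ in \eqref{eq:box}, let $q$ be given by Lemma~\ref{lem:NM}. Put $g=g_q$ and $W=W_{g_*+g}$. Then $\phi=\phi^0+v(q)$ satisfies
\[
\omega^2\partial_\tau^2\phi-\partial_x^2\phi+W'(\phi)=\mu Z
\]
for some $\mu=O(\eps^{-C}\alpha)$, and it satisfies \eqref{eq:bc} for all $n\ne2$. We use the two parameters to make $m_2(v)$ and $\mu$ vanish. By \eqref{eq:vexp} and Lemma~\ref{lem:controls}(2),
\begin{equation}\label{eq:m2}
m_2(v)=-\nu\eps\alpha\,(c_2+o(1)).
\end{equation}

To compute $\mu$, consider the averaged pressure
\[
\mathsf P(x)=\int_\T\Big(\tfrac12(\partial_x\phi)^2+\tfrac12\omega^2(\partial_\tau\phi)^2-W(\phi)\Big)\ud\tau .
\]
It tends to $0$ at infinity, and $\mathsf P'=-\mu\int_\T Z\,\partial_x\phi\ud\tau$. Therefore, at $x_1=2\log(1/\alpha)$,
\begin{equation}\label{eq:Pmu}
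\mathsf P(x_1)=\mu\,\pi c_0\eps\Big(\int_\R(S')^2\ud Y+o(1)\Big).
\end{equation}
At $x_1$ we have $1-H=O(\alpha^2)$, and $u=\phi-H$ is $O(\alpha)$. Hence
\[
\mathsf P(x_1)=\pi(u_0'^2-u_0^2)+\frac\pi2(u_1'^2-\eps^2u_1^2)+\frac\pi2\sum_{n\ge2}(u_n'^2+k_n^2u_n^2)+O(\alpha^3).
\]
By \eqref{eq:vexp} and Lemma~\ref{lem:controls}(3), the first term is $o(\eps^2\alpha^2)$, and the sum equals $\gamma_2^2(1+o(1))$.

On $[0,x_1]$ we have $u^0=\alpha\psi_1\cos\tau+O(\eps^{-C}\alpha^2)$. There $v_1$ solves $(L_0-\omega^2)v_1=O(\eps^{-C}\alpha^2)$, with $v_1'(0)=0$ and $v_1(0)=O(\eps\alpha)$. So
\[
u_1=\alpha(1+O(\eps))\psi_1+O(\eps^{-C}\alpha^2)\quad\text{in }C^1([0,x_1]).
\]
Since $\psi_1'^2-\eps^2\psi_1^2=-\eps^2\varkappa+O(\alpha^2)$ at $x_1$, we conclude that
\begin{equation}\label{eq:P}
\mathsf P(x_1)=\frac\pi2\,\eps^2\alpha^2\,(\nu^2-1+o(1)).
\end{equation}

By Lemma~\ref{lem:L}, $c_2$ takes the values $\pm\sin(k_2\rho_K)$, with opposite signs, at the two endpoints $L=L_*\pm\rho_K$. So \eqref{eq:m2} has opposite signs on these two sides of the rectangle \eqref{eq:box}. By \eqref{eq:P}, $\mathsf P(x_1)$ has opposite signs on the sides $\nu=\frac12$ and $\nu=2$. Both functions are continuous. The Poincar\'e--Miranda theorem \cite{Mir} gives a common zero, and then $\mu=0$ by \eqref{eq:Pmu}. Thus $\phi$ solves \eqref{eq:half}--\eqref{eq:bc}.

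It remains to check the bounds. Take $z_1=2A$, and let $z_0$ be $\frac14\min I$ times the value of $\alpha$ at $L=L_*$. Then $g$ is supported in $[z_0,z_1]$, and $|\phi|\le1+z_1$. By \eqref{eq:gq}, \eqref{eq:gbar} and Lemma~\ref{lem:NM},
\[
\|g\|_{C^N}\lesssim\alpha\eps^{-3N}+\alpha^{d},
\]
which tends to $0$ if $M\ge3N$. By the definition of $u^0$ and \eqref{eq:vbounds}, $\|\boldsymbol\phi(t)-\mathbf H\|_{H^1\times L^2}\lesssim\eps^{1/2}$. Also $\phi(0,0)=-\frac\alpha2(1+o(1))\le-z_0$. The bounds on higher derivatives follow from Lemma~\ref{lem:NM} and \eqref{eq:tame}, with $\kappa=\eps/8$.
\end{proof}

\subsection{Infinitely many scales}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume $N\ge2$ and $\delta<1$. We apply Proposition~\ref{prop:one} with a sequence of parameters $(N_j,\delta_j)$. Denote its outputs by $z_{0,j},z_{1,j},N_{*,j},\delta_{*,j}$, and its loss of derivatives by $s'=\varsigma_j(s)$. We may take $\varsigma_j$ nondecreasing with $\varsigma_j(s)\ge s$. Start from $(N_1,\delta_1)=(N,\delta/2)$ and choose inductively
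\[
N_j\ge\max\big(N_{j-1},\,N_{*,j-1},\,\varsigma_{j-1}\circ\dots\circ\varsigma_1(j)\big),\qquad \delta_j\le\tfrac12\min(\delta_{j-1},\,\delta_{*,j-1},\,z_{0,j-1}).
\]

Fix $l\in\N$. For $j=l,l-1,\dots,1$, in this order, let $(g_j^l,\phi_j^l)$ be given by Proposition~\ref{prop:one} with
\[
g_*=\sum_{j<i\le l}g_i^l .
\]
This is allowed, because $g_*$ is supported in $[0,z_{0,j}]$ and $\|g_*\|_{C^{N_{*,j}}}\le2\delta_{j+1}\le\delta_{*,j}$. For $i<j$, the function $g_i^l$ is supported above $z_{1,j}$, whereas $|\phi_j^l|\le1+z_{1,j}$. So all of $\phi_1^l,\dots,\phi_l^l$ solve \eqref{eq:field} for the single potential $W_{g^l}$, where $g^l=\sum_{i\le l}g_i^l$.

We let $l\to\infty$. Fix $j\ge2$, and put $s_1=j$ and $s_{i+1}=\varsigma_i(s_i)$. Since $N_j\ge s_j$, the tail $\sum_{i\ge j}g_i^l$ is bounded in $C^{s_j}$, uniformly in $l$. By the last assertion of Proposition~\ref{prop:one} and downward induction on $i<j$, the functions $g_i^l$ and $e^{\kappa_i\langle x\rangle}(\phi_i^l-H)$ are bounded in $C^{s_i}$, and hence in $C^j$.

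As $j$ is arbitrary, there is a subsequence along which $g^l\to g$ in $C^\infty$ and, for every $j$, $\phi_j^l\to\phi_j$ in $C^\infty_{\rm loc}$. The function $g$ is supported in $[0,\delta]$, and $\|g\|_{C^N}\le\delta$. In particular $|g(z)|\le\delta z$, so $W=W_g$ is positive outside $\{\pm1\}$ and satisfies (1). The $\phi_j$ inherit the bounds of Proposition~\ref{prop:one}. They are nonstationary because $\phi_j(\pi/\omega_j,0)=-\phi_j(0,0)\ne0$. This proves (2).

Finally, suppose that $\phi_j$ satisfies \eqref{eq:AS}, and let $t$ run through the multiples of its period. Then $y(t)$ stays bounded along these times, since $\phi_j(0,\cdot)$ tends to constants at infinity. It follows that $\boldsymbol\phi_j(0)$ is a translate of $\mathbf H_c$. By uniqueness, $\phi_j$ is a travelling kink. Being periodic, it is stationary, which is a contradiction.
\end{proof}

\appendix
\section{Two technical lemmas}\label{app}
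\begin{proof}[Proof of Lemma~\ref{lem:L}]
The zeros of $c_2$ are $L_j=(j\pi-\vartheta(k_2))/k_2$, $j\in\Z$. We consider $j$ in a window of fixed length near $k_2M\log(1/\eps)/(\pi\eps)$. Let $q_n=\sqrt{(n^2-1)/3}$. Then $k_n/k_2=q_n+O(\eps^2)$ and $\eps^2j\to0$. Therefore
\[
k_nL_j+\theta_n=\pi q_nj+\vartheta(q_n\sqrt3)-q_n\vartheta(\sqrt3)-\tfrac\pi2\,\mathbf 1_{\{n\text{ even}\}}+o(1).
\]
Each $q_n$ is either an integer or irrational.

Suppose that $n\ge3$ and that $q=q_n$ is an integer. Then $q\ge4$. We show that
\[
\vartheta(q\sqrt3)-q\vartheta(\sqrt3)\notin\tfrac\pi2\Z,
\]
so that $|c_n|$ is bounded below at every $L_j$ in the window. We have $e^{2i\vartheta(q\sqrt3)}=\beta_q/\overline{\beta_q}$, where
\[
\beta_q=(1-q\sqrt{-3})(1-2q\sqrt{-3}).
\]
If the claim failed, then $\beta_q\overline{\beta_1}^{\,q}=\pm\overline{\beta_q}\,\beta_1^q$. In the Eisenstein integers, $1-2\sqrt{-3}$ is a prime of norm $13$ that divides $\beta_1$ and does not divide $\overline{\beta_1}$. Its $q$th power would then divide $\beta_q$, so that $13^q\le(1+3q^2)(1+12q^2)$. This is false for $q\ge4$.

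If $q_n$ is irrational, then $\pi q_nj$ is equidistributed modulo $\pi$. In a long enough window, and uniformly in the initial phase, the proportion of $j$ for which $|c_n|<1/(4K)$ at $L=L_j$ is at most $1/(2K)$. So some $j$ in the window works for all $3\le n\le K$. We take $L_*=L_j$ and use $|\partial_Lc_n|\le K$.
\end{proof}

\begin{lemma}\label{lem:ortho}
Let $0\le\beta\le1$, and let $\kappa_n\ge1$ satisfy $\kappa_{n+1}-\kappa_n\ge1$. Let $(a_n)$ be a bounded family in $C^3$ on a compact interval, and let $h$ be supported in that interval. Then
\[
\sum_n\kappa_n^{2\beta}\Big|\int h(\xi)\,a_n(\xi)\,e^{i\kappa_n\xi}\ud\xi\Big|^2\lesssim\sup_n\|a_n\|_{C^3}^2\,\|h\|_{H^\beta}^2 .
\]
\end{lemma}
\begin{proof}
Normalize the supremum to $1$, and extend the $a_n$ to a bounded family in $C^3(\R)$ with a fixed compact support. Then $|\widehat{a_n}(\zeta)|\lesssim\langle\zeta\rangle^{-3}$. Hence $\kappa_n^\beta$ times the $n$th integral is bounded by a multiple of
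\[
\int\langle\kappa_n+\zeta\rangle^{-2}\langle\zeta\rangle^\beta|\hat h(\zeta)|\ud\zeta .
\]
Apply the Cauchy--Schwarz inequality and $\sum_n\langle\kappa_n+\zeta\rangle^{-2}\lesssim1$.
\end{proof}

\end{document}
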